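\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amscd,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{klem}{Key Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\qgr}{\text{-}\mathrm{qgr}}
\newcommand{\md}{\text{-}\mathrm{mod}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Noncommutative Deformations of Wreath Product Singularities
and Their Crepant Resolutions.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $H_\xi$ be a symplectic reflection algebra for the wreath product
$\Gamma=G\wr S_n$, where $G$ is any nontrivial finite subgroup of $SL_2\C$.
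Let $U_\xi=eH_\xi e$, and let $R$ be the filtered $\Z$-algebra attached to
$\xi$ and a projective crepant resolution of $\C^{2n}/\Gamma$. We give explicit
necessary and sufficient conditions on $\xi$ for
\begin{itemize}
\item[(1)] the natural functor $U_\xi\md\to R\qgr$ to be an equivalence,
\item[(2)] the idempotent $e$ to induce a Morita equivalence between $H_\xi$
and $U_\xi$.
\end{itemize}
The second result proves Etingof's conjecture on aspherical parameters, which
was known for cyclic $G$. Together with work of Losev it implies the first.
\end{abstract}

\section{Introduction}

Let $G$ be a finite subgroup of $SL_2\C$, and let $\Gamma=\Gamma_n=G\wr S_n$
act on $V=(\C^2)^n$. The singularity $V/\Gamma$ has crepant resolutions $X$. It
also has noncommutative deformations $U$, the spherical subalgebras of the
symplectic reflection algebras of [EG]. The problem of Gordon and Stafford is to
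relate the two by a filtered $\Z$-algebra $R$ which fits into a diagram
\[
\begin{CD}
U\md @>{\simeq}>> R\qgr\\
@V{\gr}VV @VV{\gr}V\\
\OO(V/\Gamma)\md @>>> \coh X.
\end{CD}
\]
Here $U\md$ is the category of finitely generated modules, and $R\qgr$ is the
category of finitely generated graded modules modulo the bounded ones.

Gordon and Stafford [GS] treated the case $G=1$. Musson [M] solved the problem
for $n=1$, cyclic $G$ and dominant parameters, and Boyarchenko [Bo] treated
$n=1$ and all $G$. Braden, Proudfoot and Webster [BPW] constructed $R$ in
general, and showed that the top arrow is an equivalence for sufficiently
positive parameters. It remains to say exactly for which parameters this
happens. For cyclic $G$ the answer is due to Losev [L3], and the parameters at
which $U$ has infinite global dimension had been found by Dunkl and Griffeth
[DG]. Both arguments use category $\OO$, which is not available when $G$ has type
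$D$ or $E$. For general $G$, Etingof [E] conjectured a list of these parameters
and proved one inclusion, and the results of [L3] reduce the problem to the other
inclusion. In this paper we prove that inclusion, and so obtain the answer for
all $G$, $n$ and $X$.

We need some notation. Assume that $G\ne1$ and $n\ge2$. Let $Q$ be the affine
root lattice attached to $G$ by the McKay correspondence, $\delta$ the minimal
positive imaginary root, and $\Phi\subset Q$ the finite root system. The algebras
$H_\xi$ and $U_\xi=eH_\xi e$ depend on $\xi\in\Hom(Q,\C)$, as explained in
Section \ref{QV}. Set
\[ \Delta=\{\pm\delta\}\cup\{\alpha+m\delta\mid\alpha\in\Phi,\ |m|<n\}. \]
The hyperplanes $\beta^\perp$ with $\beta\in\Delta$ cut $\Hom(Q,\mathbb R)$ into
chambers. Each chamber $C$ gives a projective crepant resolution $X_C$ of
$V/\Gamma$, and every such resolution arises in this way. To each
$\beta\in\Delta$ we attach a finite set $S_\beta=-S_\beta$ of rational numbers:
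\begin{align*}
S_{\pm\delta}&=\Big\{\frac12-\frac pq\ \Big|\ p,q\in\Z,\ 0<p<q\le n\Big\},\\
S_{\alpha+m\delta}&=\Big\{j\in\frac m2+\Z\ \Big|\ (|j|+1)^2\le n+\frac{m^2}4\Big\}.
\end{align*}
Call $\xi$ {\it singular} if $\xi(\beta)\in S_\beta$ for some $\beta\in\Delta$,
and {\it regular} otherwise. Call $\xi$ {\it $C$-dominant} if
\[ \xi(\beta)\in S_\beta+\Z\quad\Longrightarrow\quad\xi(\beta)>\max S_\beta \]
for every $\beta\in\Delta$ which is positive on $C$. Let $R$ be the $\Z$-algebra
attached to $\xi$ and a very ample line bundle on $X_C$, see (\ref{R}).

\medskip\noindent{\bf Main Theorem.} {\it
\begin{itemize}
\item[\rm(1)] The natural functor $U_\xi\md\to R\qgr$ is an equivalence if and
only if $\xi$ is $C$-dominant.
\item[\rm(2)] For every $\xi$ there is an equivalence $\gr R\qgr\simeq\coh X_C$.
\item[\rm(3)] The following are equivalent:
{\rm(a)} $\xi$ is regular;
{\rm(b)} $H_\xi eH_\xi=H_\xi$;
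{\rm(c)} $U_\xi$ has finite global dimension;
{\rm(d)} for some chamber $C$ the categories $U_\xi\md$ and $R\qgr$ are
equivalent.
\end{itemize}}

Part (2) is standard and is included to complete the diagram. The new ingredient
is the implication (a) $\Rightarrow$ (b), which completes the proof of
[E, Conjecture 5.3].

The argument runs as follows. Section \ref{QV} collects what we use from earlier
work. In Section \ref{TR} we compare traces on $U_\xi$ with traces on $H_\xi$. A
theorem of Etingof and Schedler [ES] on Poisson homology implies that the
comparison is given by a {\it square} matrix of polynomials in $\xi$. Its
determinant is nonzero where (b) holds, and zero where $H_\xi$ has a nonzero
finite dimensional module killed by $e$. By induction on $n$, a counterexample to
the conjecture would therefore produce such modules along a whole hypersurface.
In Section \ref{FD} we find all hypersurfaces with this property. The conjecture
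is deduced in Section \ref{MT}, and the Main Theorem in Section \ref{PF}.

\section{Quiver Varieties and $\Z$-algebras.}\label{QV}

Identify $Q$ with the group of virtual characters of $G$, and write $\chi_\beta$
for the character corresponding to $\beta$. The simple roots
$\alpha_0,\dots,\alpha_r$ are the irreducible characters, $\alpha_0$ is the
trivial one, and $\delta$ is the regular character. The invariant form satisfies
\begin{equation}\label{form}
(\beta,\beta)=\frac1{|G|}\sum_{\gamma\in G}(2-\tr\gamma)\,
\chi_\beta(\gamma)\chi_\beta(\gamma^{-1}).
\end{equation}
The system $\Phi$ has base $\alpha_1,\dots,\alpha_r$. The real roots are the
elements $\beta=\alpha+N\delta$ with $\alpha\in\Phi$ and $N\in\Z$. For these
$(\beta,\beta)=2$, and $N$ is the coefficient of $\alpha_0$.

Given $\xi\in\Hom(Q,\C)$, define $\lambda\in\Hom(Q,\C)$ and $k\in\C$ by
\[ \lambda|_\Phi=\xi|_\Phi,\qquad\lambda(\delta)=1,\qquad k=\xi(\delta)-\tfrac12. \]
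Let $z=\sum c_\gamma\gamma$ be the central element of $\C G$ with
$\chi_\beta(z)=|G|\lambda(\beta)$ for all $\beta$. The coefficient of the identity
in $z$ is $1$. Let $\omega$ be the symplectic form on $\C^2$. For $u\in\C^2$ and
$a\in\C G$ we write $u_i$ and $a_i$ for their copies in the $i$th factor. Put
$s_{ij}^\gamma=s_{ij}\gamma_i\gamma_j^{-1}$, where $s_{ij}$ is a transposition.
As in [E], $H_\xi$ is the quotient of $TV*\Gamma$ by the relations
\begin{equation}\label{rel}
\begin{split}
[u_i,v_j]&=k\sum_{\gamma\in G}\omega(\gamma u,v)s_{ij}^\gamma\qquad(i\ne j),\\
[u_i,v_i]&=\omega(u,v)\Big(z_i-k\sum_{j\ne i}\sum_{\gamma\in G}s_{ij}^\gamma\Big).
\end{split}
\end{equation}
We set $e=|\Gamma|^{-1}\sum_{w\in\Gamma}w$, and call $\xi$ {\it aspherical} if
$H_\xi eH_\xi\ne H_\xi$.

\begin{thm}[{[E, Theorems 5.4 and 5.5]}]\label{Et}
{\rm(1)} Every singular parameter is aspherical.
{\rm(2)} The algebra $U_\xi$ has infinite global dimension if and only if $\xi$
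is aspherical.
\end{thm}

To compare (1) with its statement in [E], put $\rho_m=\sqrt{n+m^2/4}$. The
hyperplanes listed there are $k=-p/q$ for $0<p<q\le n$, and
\begin{equation}\label{list}
\lambda(\alpha)+mk+N=0\qquad
(\alpha\in\Phi,\ |m|<n,\ 0\le N\le\rho_m+m/2-1),
\end{equation}
with $m,N\in\Z$. The first family says that $\xi(\delta)\in S_\delta$. Equation
(\ref{list}) says that $\xi(\alpha+m\delta)=j$, where $j\in m/2+\Z$ and
$1-\rho_m\le j\le m/2$. The pair $(-\alpha,-m)$ gives the values
$m/2\le j\le\rho_m-1$. Since $|m|<n$ we have $|m|/2\le\rho_m-1$, so together
these values make up $S_{\alpha+m\delta}$.

For a chamber $C$, let $X=X_C$ be the Nakajima quiver variety of the McKay quiver
with dimension vector $n\delta$, one dimensional framing at the vertex $0$, and
stability condition in $C$. The facts about chambers quoted in the Introduction
are proved in [BC]. Each $\chi\in\Lambda=\Hom(Q,\Z)$ gives a line bundle
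$\OO(\chi)$, which is ample if $\chi\in C$. The filtered quantizations of $X$ are
sheaves of algebras $\A_\xi$, indexed by their periods $\xi\in\Hom(Q,\C)$. By
[EGGO] and [L2, Sections 5 and 6] we have $H^0(X,\A_\xi)\cong U_\xi$. We say that
{\it localization holds} for $(\xi,C)$ if $\A_\xi\otimes_{U_\xi}-$ and its right
adjoint $H^0(X,-)$ are equivalences between $U_\xi\md$ and the category
$\coh\A_\xi$ of coherent $\A_\xi$-modules.

We recall the construction of $R$ from [BPW, Sections 5.1 and 5.2]. The bundle
$\OO(\chi)$ quantizes to an invertible $\A_{\xi+\chi}$-$\A_\xi$-bimodule
$\A(\xi+\chi,\xi)$, whose space of global sections we denote by
$B(\xi+\chi,\xi)$. Choose $\eta\in\Lambda\cap C$ with $\OO(\eta)$ very ample, and
set
\begin{equation}\label{R}
R=\bigoplus_{i\ge j\ge0}B(\xi+i\eta,\xi+j\eta),
\end{equation}
with matrix multiplication. The natural functor in the Main Theorem is
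\[ \phi:M\longmapsto\bigoplus_{i\ge0}B(\xi+i\eta,\xi)\otimes_{U_\xi}M. \]

\begin{thm}[{[BPW, Section 5.2]}]\label{Zalg}
For every $\xi$, tensoring over $R$ with $\bigoplus_{i\ge0}\A(\xi,\xi+i\eta)$
gives an equivalence $R\qgr\to\coh\A_\xi$.
\end{thm}

The results of [L3] are phrased in terms of certain singular hyperplanes, which
for quiver varieties are given by the recipe of [BL, Section 9]. We check that
they are ours. To a positive root $\beta\in\Delta$ one attaches the transverse
slice along the wall $\beta^\perp$. It is a quiver variety with one vertex,
dimension $v$ and framing $w=\beta_0+v(\beta,\beta)$. Here $\beta_0$ is the
coefficient of $\alpha_0$, and $v$ is maximal such that the quiver variety with
dimension vector $n\delta-v\beta$ is nonempty. The hyperplane $\xi(\beta)=j$ is
singular when the algebra quantizing the slice with period $j$ has infinite global
dimension.

For $\beta=\delta$ the slice is the Hilbert scheme of $n$ points in $\C^2$, and
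these periods form $S_\delta$. For $\beta=\alpha+m\delta$ it is $T^*Gr(v,w)$,
where $v$ is maximal with $v(v+m)\le n$ and $w=m+2v$. The periods in question are
those of the differential operators on $\OO(-1),\dots,\OO(1-w)$, namely the
$j\in m/2+\Z$ with $|j|+1\le v+m/2$. Since $(v+m/2)^2=v(v+m)+m^2/4$, they form
$S_\beta$. Thus $\xi$ is $C$-dominant exactly when it is regular and $C$ lies in
the chamber determined by $\xi$ in the sense of [L3, Section 1.3].

\begin{thm}\label{Lo}
\begin{itemize}
\item[\rm(1)] {\rm([MN, Theorem 1.1], [GL])} The derived global sections functor
$D^b(\coh\A_\xi)\to D^b(U_\xi\md)$ is an equivalence if and only if $U_\xi$ has
finite global dimension.
\item[\rm(2)] {\rm([L3, Theorem 1.5.1 and Section 1.7.2])} If $\xi$ is
$C$-dominant, then $H^0(X_C,-)$ is exact on $\coh\A_\xi$.
\item[\rm(3)] {\rm([L3])} Suppose that the $\xi$ for which $U_\xi$ has infinite
global dimension are exactly the singular ones. Then localization holds for
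$(\xi,C)$ only if $\xi$ is $C$-dominant.
\end{itemize}
\end{thm}

Part (3) comes from the result, stated in [L3, Section 1.3], that Conjectures
1.3.1 and 1.3.2 of that paper imply Conjecture 1.3.4. The first of these is part
(1), and the second is the hypothesis of part (3).

\section{Traces.}\label{TR}

In this section $(V,\omega)$ is any symplectic vector space and $\Gamma$ is any
finite subgroup of $Sp(V)$. For a symplectic reflection $s\in\Gamma$, let $p_s$
be the projection onto the plane $(1-s)V$ along $V^s$, and put
$\omega_s(u,v)=\omega(p_su,p_sv)$. Let $P$ be the space of conjugation invariant
functions $c$ on the set of symplectic reflections. The algebra $H_c$ is the
quotient of $TV*\Gamma$ by the relations
\begin{equation}\label{gen}
[u,v]=\omega(u,v)+\sum_sc_s\omega_s(u,v)s .
\end{equation}
For $\Gamma_n$ these are the relations (\ref{rel}), with $c_s=-2k$ for
$s=s_{ij}^\gamma$. Let $\bH$ be the $\C[P]$-algebra defined by (\ref{gen}), and
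put $\bU=e\bH e$ and $U_c=eH_ce$. We filter $\bH$ by placing $V$ in degree one,
and $\Gamma$ and $\C[P]$ in degree zero. By [EG, Theorem 1.3 and Section 2],
\[ \gr\bH=\C[P]\otimes(SV*\Gamma),\qquad\gr\bU=\C[P]\otimes(SV)^\Gamma, \]
and the commutator in $\bU$ induces the standard Poisson bracket, of degree $-2$,
on $(SV)^\Gamma$.

Let $\Sigma(\Gamma)\subseteq P$ be the set of $c$ such that $H_ceH_c\ne H_c$. A
{\it parabolic} subgroup $\Gamma'$ is the stabilizer of a point of $V$. We write
$\Sigma(\Gamma')\subseteq P$ for the set of $c$ whose restriction to $\Gamma'$ is
aspherical. It does not matter whether $\Gamma'$ acts on $V$ or on
$V/V^{\Gamma'}$, since the two algebras differ by a tensor factor which is a Weyl
algebra. Let $\Sigma'(\Gamma)$ be the union of the $\Sigma(\Gamma')$ over all
proper parabolic subgroups. The next lemma is a known consequence of [L1]. For
rational Cherednik algebras see [BE, Section 4].

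\begin{lem}\label{par}
{\rm(1)} $\Sigma'(\Gamma)\subseteq\Sigma(\Gamma)$.\\
{\rm(2)} If $V^\Gamma=0$ and $c\notin\Sigma'(\Gamma)$, then $H_c/H_ceH_c$ is
finite dimensional.
\end{lem}

\noindent{\bf Proof.} Let $b\in V\cong V^*$ have stabilizer $\Gamma'$. Let $H'_c$
and $e'$ be the algebra and the idempotent for $\Gamma'$ acting on $V$, and put
$K=H_c/H_ceH_c$ and $K'=H'_c/H'_ce'H'_c$. By [L1, Theorem 1.2.1], the completion
at $b$ of the Rees algebra of $H_c$ is a matrix algebra over the completion at
$0$ of the Rees algebra of $H'_c$. Modulo the Rees parameter $\hbar$ this is the
usual Morita equivalence of completed skew group rings [L1, Section 2], which
matches the projective modules generated by $e$ and $e'$. Projective modules lift
uniquely, so the ideals generated by $e$ and $e'$ correspond.

Now factor out these ideals, then the $\hbar$-torsion, and then $\hbar$. As
completion is exact, we find that the completion of $\gr K$ at $b$ is a matrix
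algebra over the completion of $\gr K'$ at $0$. So the image of $b$ in $V/\Gamma$
lies in the support of $\gr K$ if and only if $K'\ne0$. This gives (1). Under the
hypotheses of (2) it shows that the finitely generated $(SV)^\Gamma$-module
$\gr K$ is supported at the origin. \qed

\medskip
Let $w_1,\dots,w_\nu$ represent the conjugacy classes of elements $w\in\Gamma$
with $V^w=0$. Konstein and Tyutin [KT] showed that every $H_c$ has exactly $\nu$
independent traces. We need this over $\C[P]$, and include a proof.

\begin{lem}\label{free}
The $\C[P]$-module $T=\bH/[\bH,\bH]$ is free with basis $w_1,\dots,w_\nu$.
\end{lem}

\noindent{\bf Proof.} We first show that if $w\in\Gamma$ and $\omega_s$ is nonzero
on $V^w$, then
\begin{equation}\label{drop}
\dim V^{sw}<\dim V^w .
\end{equation}
Indeed $p_s(V^w)=(1-s)V$. A vector in $(1-s)V\cap(1-w)V$ is orthogonal to $V^w$,
hence to $p_s(V^w)$, and so is zero. If $swv=v$, then $(w-1)v=(s^{-1}-1)v$ lies
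in this intersection. Thus $V^{sw}=V^s\cap V^w$, which is a proper subspace of
$V^w$.

Let $T'$ be the $\C[P]$-span of the $w_i$ in $T$. We show that the image of
$v_1\cdots v_dw$ lies in $T'$ for all $v_i\in V$ and $w\in\Gamma$, by induction on
$d$ and then on $\dim V^w$. We may ignore terms of degree less than $d$, and so
may reorder the $v_i$. For $u\in V$, the commutator $[u,v_2\cdots v_dw]$ equals
$(u-w(u))v_2\cdots v_dw$ up to such terms. Since $V=V^w\oplus(1-w)V$, we may
assume that all $v_i$ lie in $V^w$. If $V^w=0$, this leaves only $d=0$, and $w$ is
conjugate to some $w_i$.

Otherwise choose $x\ne0$ in the symplectic space $V^w$, and $g\in S^{d+1}(V^w)$
with $\{x,g\}=v_1\cdots v_d$. Lift $g$ to a linear combination $\tilde g\in\bH$ of
products of $d+1$ elements of $V^w$. As $x$ commutes with $w$, equation
(\ref{gen}) gives
\[ [x,\tilde gw]=[x,\tilde g]w=v_1\cdots v_dw+\sum_sc_sh_s\,sw \]
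up to terms of lower degree. Here each $h_s$ is a combination of products of $d$
elements of $V$, and the sum is over those $s$ for which $\omega_s$ is nonzero on
$V^w$. By (\ref{drop}) and induction the sum lies in $T'$. Hence $T=T'$.

The algebra $H_0$ is the skew group ring of $\Gamma$ over the Weyl algebra of
$V$. By [AFLS], $\dim HH_j(H_0)$ is the number of conjugacy classes with
$\dim V^w=j$. In particular $\dim HH_0(H_0)=\nu$ and $HH_1(H_0)=0$. The
Hochschild complex of $\bH$ over $\C[P]$ consists of free modules, and specializes
at $c=0$ to that of $H_0$. Therefore $\mathrm{Tor}_1^{\C[P]}(T,\C_0)$ is a
quotient of $HH_1(H_0)$, where $\C_0$ is the residue field at $0$. So $T$ is free
of rank $\nu$ near $0$. A module of rank $\nu$ over a domain which is generated
by $\nu$ elements is free on them. \qed

\medskip
Consider the following condition on the zeroth Poisson homology of $V/\Gamma$:
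\begin{equation}\label{Alev}
\dim\ (SV)^\Gamma/\{(SV)^\Gamma,(SV)^\Gamma\}=\nu .
\end{equation}

\begin{thm}\label{det}
Suppose that $V^\Gamma=0$ and that {\rm(\ref{Alev})} holds. Then there is a
nonzero polynomial $D\in\C[P]$ such that
\[ \Sigma(\Gamma)=\Sigma'(\Gamma)\cup\{c\mid D(c)=0\}. \]
\end{thm}

\noindent{\bf Proof.} Choose homogeneous elements $f_1,\dots,f_\nu$ which span
$(SV)^\Gamma$ modulo brackets, and lift them to $a_1,\dots,a_\nu\in\bU$. A bracket
of homogeneous elements is the leading term of a commutator, or zero. So by
induction on the degree,
\begin{equation}\label{span}
\bU=\sum_i\C[P]a_i+[\bU,\bU].
\end{equation}
Using Lemma \ref{free}, write $a_i=\sum_jd_{ij}w_j$ in $T$, and let
$D=\det(d_{ij})$. The fibre of $T$ at $c$ is $H_c/[H_c,H_c]$. It has the $w_j$ as
a basis, and by (\ref{span}) the image of $U_c$ in it is spanned by the $a_i$.
Thus
\begin{equation}\label{crit}
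D(c)\ne0\quad\Longleftrightarrow\quad H_c=U_c+[H_c,H_c].
\end{equation}

Suppose that $c\notin\Sigma(\Gamma)$, and write $1=\sum x_iey_i$. Any $h\in H_c$
equals $\sum hx_iey_i$, which is congruent to $\sum ey_ihx_ie$ modulo commutators.
Hence $D(c)\ne0$. This applies to $c=0$ because $H_0$ is simple, so $D\neq0$.
With Lemma \ref{par}(1) we obtain one inclusion.

Now suppose that $c\in\Sigma(\Gamma)\setminus\Sigma'(\Gamma)$. By Lemma
\ref{par}(2), $M=H_c/H_ceH_c$ is a nonzero finite dimensional $H_c$-module. Its
character vanishes on $U_c+[H_c,H_c]$, but not on $1$. So $D(c)=0$ by
(\ref{crit}). \qed

\medskip
The theorem applies to wreath products because of the following result, which was
conjectured by Alev.

\begin{thm}[{[ES, Section 1.2]}]\label{ES}
Equation {\rm(\ref{Alev})} holds for $G\wr S_n$ acting on $(\C^2)^n$, for all $n$
and all nontrivial finite subgroups $G$ of $SL_2\C$.
\end{thm}

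\section{Finite Dimensional Modules.}\label{FD}

We return to $\Gamma=\Gamma_n$ with $n\ge2$. For a finite dimensional
representation $E$ of $\Gamma$, let $Z_E$ be the set of $\xi$ such that the
action of $\Gamma$ on $E$ extends to $H_\xi$. By a result of Losev
[E, Proposition 2.4], $Z_E$ is Zariski closed.

\begin{klem}
Suppose that $E\ne0$ and $E^\Gamma=0$. Then any irreducible hypersurface $Z$
contained in $Z_E$ is one of the hyperplanes {\rm(\ref{list})}.
\end{klem}

We fix $E$ and $Z$ as in the statement, and begin with an identity for the
character $\chi_E$. Recall that an element of $\Gamma$ is determined up to
conjugacy by the lengths of the cycles of its underlying permutation together with
their {\it cycle products}, which are conjugacy classes in $G$.

\begin{lem}\label{ident}
Let $J$ be a nonempty subset of $\{1,\dots,n\}$. Let $w$ be the product of a
cyclic permutation of $J$ and an element of the wreath product on the complement
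of $J$. Then at every point of $Z_E$,
\begin{equation}\label{cut}
\sum_{i\in J}\chi_E(wz_i)
=k\sum_{\substack{i\in J\\ j\notin J}}\sum_{\gamma\in G}\chi_E(ws_{ij}^\gamma)
+k\sum_{\substack{i,j\in J\\ i<j}}\sum_{\gamma\in G}
(2-\tr\gamma)\chi_E(ws_{ij}^\gamma).
\end{equation}
\end{lem}

\noindent{\bf Proof.} Choose $x,y\in\C^2$ with $\omega(x,y)=1$, and put
$x_J=\sum_{i\in J}x_i$ and $y_J=\sum_{i\in J}y_i$. These commute with $w$, so
$w[x_J,y_J]$ has trace zero on $E$. We expand $[x_J,y_J]$ by (\ref{rel}). Since
$s_{ji}^\gamma=s_{ij}^{\gamma^{-1}}$, the coefficient of $s_{ij}^\gamma$ for $i<j$
in $J$ is
\[ k\big(\omega(\gamma x,y)+\omega(\gamma^{-1}x,y)-2\big)=k(\tr\gamma-2). \]
The remaining terms give the other two sums. \qed

\medskip
The elements occurring in (\ref{cut}) have the following cycles.
\begin{itemize}
\item[(i)] In $w\gamma_i$ with $i\in J$, the cycle $J$ has product $\gamma$.
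\item[(ii)] In $ws_{ij}^\gamma$ with $i\in J$ and $j\notin J$, the cycle $J$ is
joined to the cycle containing $j$. If $w\in S_n$, the new cycle has trivial
product.
\item[(iii)] In $ws_{ij}^\gamma$ with $i,j\in J$, the cycle $J$ is cut into two
cycles, with products $\gamma$ and $\gamma^{-1}$.
\end{itemize}
In each case the other cycles of $w$ and their products are unchanged.

\begin{lem}\label{hyp}
$Z$ is a hyperplane, and $k$ is not constant on $Z$.
\end{lem}

\noindent{\bf Proof.} For $w=1$ and $J=\{1\}$, equation (\ref{cut}) is an affine
linear condition on $\xi$ which fails when $z=1$ and $k=0$. So $Z$ is a
hyperplane.

Suppose that $k$ is constant on $Z$. Then the coefficients $c_\gamma$ of $z$, for
$\gamma$ in the nontrivial conjugacy classes, are coordinates on $Z$. They occur
only on the left side of (\ref{cut}). By (i), the conjugacy class of $w\gamma_i$
depends only on $w$, $J$ and the class of $\gamma$. It follows that
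$\chi_E(w\gamma_i)=0$ for $\gamma\ne1$. In other words, $\chi_E$ vanishes on every
element having a nontrivial cycle product.

Now take $w=\sigma\in S_n$, and let $J$ be a cycle of $\sigma$. The last sum in
(\ref{cut}) vanishes, by (iii) for $\gamma\ne1$ and because $2-\tr\gamma=0$ for
$\gamma=1$. Using (ii) we are left with
\[ |J|\,\chi_E(\sigma)=k|G|\sum_{i\in J,\,j\notin J}\chi_E(\sigma s_{ij}). \]
Each $\sigma s_{ij}$ has one cycle fewer than $\sigma$, and the sum is empty when
$\sigma$ is an $n$-cycle. By induction $\chi_E(\sigma)=0$ for all $\sigma$. For
$\sigma=1$ this contradicts $E\ne0$. \qed

\medskip
Let $H^{(1)}_\lambda$ be the algebra (\ref{rel}) for $n=1$. By
[CBH, Theorem 7.4], taking the $G$-character is a bijection from its finite
dimensional simple modules to the simple roots of the system of real roots
$\beta$ with $\lambda(\beta)=0$.

\begin{lem}\label{shape}
There are a positive real root $\beta$ and a representation $\pi$ of $S_n$ such
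that $E\cong Y^{\otimes n}\otimes\pi$, where $Y$ is the $G$-module with character
$\chi_\beta$.
\end{lem}

\noindent{\bf Proof.} By Lemma \ref{hyp}, $Z_0=Z\cap\{k=0\}$ is a hyperplane in
the affine space of all $\lambda$ with $\lambda(\delta)=1$. When $k=0$ we have
$H_\xi=(H^{(1)}_\lambda)^{\otimes n}*S_n$. So for $\lambda\in Z_0$ the algebra
$H^{(1)}_\lambda$ has a nonzero finite dimensional module. Thus $Z_0$ is covered
by the countably many hyperplanes $\lambda(\beta)=0$, with $\beta$ a positive real
root, and must be equal to one of them. These hyperplanes are distinct, so we can
choose $\lambda\in Z_0$ lying on no other.

For this $\lambda$, the only finite dimensional simple $H^{(1)}_\lambda$-module is
a module $Y$ with character $\chi_\beta$. By Clifford theory, each composition
factor of the $H_\xi$-module $E$ is the tensor product of $Y^{\otimes n}$ with a
representation of $S_n$. Restricting to $\Gamma$ gives the result. \qed

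\medskip
\noindent{\bf Proof of the Key Lemma.} Let $\beta$, $Y$ and $\pi$ be as in Lemma
\ref{shape}. Put $d=\dim Y$, and let $\psi$ be the character of $\pi$. Write
$\psi_1,\psi_2,\psi_3$ for its values on the identity, a transposition and a
$3$-cycle, with $\psi_3=0$ if $n=2$. If $w\in\Gamma$ has underlying permutation
$\sigma$, then $\chi_E(w)$ is $\psi(\sigma)$ times the product of the values of
$\chi_\beta$ on the cycle products of $w$.

Apply (\ref{cut}) with $w=1$ and $J=\{1\}$, and divide by $|G|d^{n-1}$. This
gives
\[ \lambda(\beta)\psi_1=k(n-1)\psi_2 . \]
Thus $Z$ is the hyperplane $\lambda(\beta)=\kappa k$, where $\kappa$ is the
rational number $(n-1)\psi_2/\psi_1$. Next apply (\ref{cut}) with $w=s_{12}$ and
$J=\{1,2\}$, and divide by $|G|d^{n-2}$. By (\ref{form}),
\[ 2\lambda(\beta)\psi_2=2k(n-2)\psi_3+k(\beta,\beta)\psi_1 . \]
Since $(\beta,\beta)=2$ and $Z$ has points with $k\ne0$, we obtain
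\begin{equation}\label{two}
\kappa\psi_2=(n-2)\psi_3+\psi_1 .
\end{equation}

Consider the Jucys--Murphy element $L=\sum_{i<n}s_{in}$. We have
$\psi(L)=\kappa\psi_1$, and by (\ref{two}),
\[ \psi(L^2)=(n-1)\psi_1+(n-1)(n-2)\psi_3=(n-1)\kappa\psi_2=\kappa^2\psi_1. \]
Therefore $\psi((L-\kappa)^2)=0$. On an irreducible representation of $S_n$, the
element $L$ is diagonalizable, and its eigenvalues are the contents of the
removable boxes of the Young diagram. These are distinct integers. Hence every
constituent of $\pi$ has exactly one removable box, and this box has content
$\kappa$. So its diagram is a rectangle with $a$ columns and $b$ rows, where
$ab=n$ and $a-b=\kappa$.

Finally write $\beta=\alpha+N\delta$ with $\alpha\in\Phi$, so that $N=\dim Y^G$.
Then
\[ 0=E^\Gamma=\big((\C^N)^{\otimes n}\otimes\pi\big)^{S_n}, \]
and Schur--Weyl duality gives $N<b$. Put $m=b-a$. Then $|m|<n$ and
$\rho_m=(a+b)/2$, so $0\le N\le b-1=\rho_m+m/2-1$. The equation of $Z$ is
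$\lambda(\alpha)+mk+N=0$, as required. \qed

\section{Morita Theory and Aspherical Parameters.}\label{MT}

\begin{thm}\label{asph}
A parameter $\xi$ is aspherical if and only if it is singular.
\end{thm}

\noindent{\bf Proof.} Let $\mathcal S_n$ be the set of singular parameters for
$\Gamma_n$. It is a finite union of hyperplanes. The definition makes sense for
$n=1$, where it gives the hyperplanes $\lambda(\alpha)=0$ with $\alpha\in\Phi$,
and we have $\mathcal S_l\subseteq\mathcal S_n$ for $l\le n$. By Theorem
\ref{Et}(1) it is enough to show that $\Sigma(\Gamma_n)\subseteq\mathcal S_n$,
and we do this by induction on $n$.

If $n=1$ and $\lambda$ is aspherical, then by Lemma \ref{par}(2) there is a finite
dimensional simple module without $G$-invariants. Its character is a real root
$\beta$ with $\lambda(\beta)=0$ which does not involve $\alpha_0$. So
$\beta\in\Phi$, as required.

Let $n\ge2$. Since $G$ acts freely on $\C^2\setminus\{0\}$, a proper parabolic
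subgroup of $\Gamma_n$ is conjugate to
$\Gamma_l\times S_{n_1}\times\dots\times S_{n_t}$, where $l<n$ and
$l+\sum n_i=n$. A parameter which is aspherical for this product is aspherical for
one of the factors. For the factor $\Gamma_l$ it then lies in $\mathcal S_l$ by
induction. The aspherical parameters for $S_{n_i}$ are $k=-p/q$ with
$0<p<q\le n_i$, see [BE, Section 4]. Hence
\begin{equation}\label{ind}
\Sigma'(\Gamma_n)\subseteq\mathcal S_n .
\end{equation}

Suppose that $\xi\in\Sigma(\Gamma_n)\setminus\mathcal S_n$. By Theorems \ref{det}
and \ref{ES} we have $D(\xi)=0$. Let $Z$ be an irreducible component of the
hypersurface $D=0$ passing through $\xi$. Then $Z\setminus\mathcal S_n$ is a
nonempty open subset of $Z$. By Theorem \ref{det} and (\ref{ind}), it is contained
in $\Sigma(\Gamma_n)\setminus\Sigma'(\Gamma_n)$. Lemma \ref{par}(2) now shows that
it is covered by the closed sets $Z_E$ with $E\ne0$ and $E^\Gamma=0$. There are
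only countably many such $E$ up to isomorphism, so $Z\subseteq Z_E$ for one of
them. By the Key Lemma $Z\subseteq\mathcal S_n$, which is a contradiction. \qed

\section{Proof of the Main Theorem.}\label{PF}

(1) Let $1_0$ be the identity of the summand $B(\xi,\xi)=U_\xi$ of $R$. Then
$\phi(M)=R1_0\otimes_{U_\xi}M$. So the composite of $\phi$ with the equivalence of
Theorem \ref{Zalg} is $\A_\xi\otimes_{U_\xi}-$, and $\phi$ is an equivalence
exactly when localization holds for $(\xi,C)$.

By Theorems \ref{asph} and \ref{Et}(2), $U_\xi$ has finite global dimension if and
only if $\xi$ is regular. Suppose that $\xi$ is $C$-dominant. For each
$\beta\in\Delta$, one of $\pm\beta$ is positive on $C$, and
$S_{-\beta}=-S_\beta$. Hence $\xi$ is regular. By Theorem \ref{Lo}(1) and (2), the
global sections functor is exact and induces an equivalence of derived categories.
Therefore localization holds. The converse is Theorem \ref{Lo}(3), whose
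hypothesis we have just verified.

\medskip\noindent
(2) The canonical bundle of $X$ is trivial, so $H^1(X,\OO(i\eta))=0$ for $i\ge0$
by the Grauert--Riemenschneider theorem. Hence
\[ \gr B(\xi+i\eta,\xi+j\eta)=H^0(X,\OO((i-j)\eta)). \]
Thus $\gr R$ is the $\Z$-algebra arising from the graded ring
$S=\bigoplus_{i\ge0}H^0(X,\OO(i\eta))$. By [M, Lemma 4.1] and Serre's theorem,
$\gr R\qgr\simeq S\qgr\simeq\coh X$.

\medskip\noindent
(3) Conditions (a), (b) and (c) are equivalent by Theorems \ref{asph} and
\ref{Et}(2). Suppose that $\xi$ is regular, and choose a chamber $C$ whose closure
contains the real part of $\xi$. If $\beta$ is positive on $C$ and
$\xi(\beta)\in S_\beta+\Z$, then $\xi(\beta)\ge0$ and $\xi(\beta)\notin S_\beta$.
But $S_\beta$ contains every $j\in S_\beta+\Z$ with $|j|\le\max S_\beta$. So $\xi$
is $C$-dominant, and (d) follows from (1).

Conversely, assume (d). For large $i$ the parameter $\xi'=\xi+i\eta$ is
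$C$-dominant, and
\[ U_\xi\md\simeq R\qgr\simeq\coh\A_\xi\simeq\coh\A_{\xi'}\simeq U_{\xi'}\md . \]
Since $U_{\xi'}$ has finite global dimension, so does $U_\xi$. \qed

\medskip
We also obtain the analogue of the multigraded Morita property in [M].

\begin{cor}
Suppose that $\xi$ is $C$-dominant and $\chi,\chi'\in\Lambda\cap\overline C$. Then
$B(\xi+\chi,\xi)$ induces a Morita equivalence, and multiplication gives an
isomorphism
\[ B(\xi+\chi+\chi',\xi+\chi)\otimes_{U_{\xi+\chi}}B(\xi+\chi,\xi)
\cong B(\xi+\chi+\chi',\xi). \]
\end{cor}

\noindent{\bf Proof.} If $\beta$ is positive on $C$, then $\chi(\beta)$ is a
nonnegative integer. So $\xi+\chi$ is $C$-dominant, and localization holds at both
$\xi$ and $\xi+\chi$. Localizing, tensoring with $\A(\xi+\chi,\xi)$ and taking
global sections is therefore an equivalence $U_\xi\md\to U_{\xi+\chi}\md$. It
sends $U_\xi$ to $B(\xi+\chi,\xi)$, so it is given by tensoring with this
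bimodule. Composing two such equivalences gives the second assertion. \qed

\section{Concluding remarks.}

We first compare our condition with the earlier ones. The resolution considered in
the introduction of [M] is the Hilbert scheme of $G$-invariant ideals of $\C[x,y]$
whose quotient is a sum of $n$ regular representations. It corresponds to the
chamber on which all positive roots are positive. Let $v_m$ be the largest integer
with $v_m(v_m+m)\le n$. For this chamber, dominance means that
\begin{itemize}
\item $k$ is not a negative nonintegral rational number with denominator at most
$n$, and
\item if $\alpha+m\delta$ is a positive real root with $m<n$, and
$\lambda(\alpha)+mk$ is an integer, then $\lambda(\alpha)+mk\ge v_m$.
\end{itemize}
The first requirement is the one familiar from [GS]. If we put $n=1$, it
disappears, and the second says that $\lambda(\alpha)>0$ whenever $\alpha\in\Phi$
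is positive and $\lambda(\alpha)\in\Z$. For cyclic $G$ this is the dominance
condition of [M].

Modules of the form $Y^{\otimes n}\otimes\pi$ with $\pi$ rectangular were
constructed by Etingof and Montarani [EM], and they are the source of Theorem
\ref{Et}(1). Gan [Ga] determined which simple finite dimensional modules deform
formally away from $k=0$. The Key Lemma is close to these results, but it does not
assume that the module is simple at $k=0$. The strategy of showing that a bad locus
has codimension one is used in [L3, Section 1.6], where it rests on a Hamiltonian
torus action with finitely many fixed points. Theorem \ref{det} needs no such
action, and it says something about other groups as well.

\begin{cor}
Let $\Gamma$ be a finite subgroup of $Sp(V)$. Suppose that {\rm(\ref{Alev})} holds
for every parabolic subgroup $\Gamma'$, including $\Gamma$, acting on
$V/V^{\Gamma'}$. Then $\Sigma(\Gamma)$ is a finite union of affine hyperplanes.
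\end{cor}

\noindent{\bf Proof.} We may assume that $V^\Gamma=0$. Restriction of parameters
is linear, and $0$ is never aspherical. So by induction $\Sigma'(\Gamma)$ is a
finite union of hyperplanes. Let $Z$ be a component of $D=0$ which is not contained
in $\Sigma'(\Gamma)$. At each point of $Z\setminus\Sigma'(\Gamma)$ there is a
nonzero finite dimensional module $E$. Fix $u,v$ with $\omega(u,v)=1$. Taking the
trace of (\ref{gen}) gives
\[ \dim E+\sum_sc_s\omega_s(u,v)\chi_E(s)=0. \]
There are countably many such equations, and each is affine linear and nontrivial.
So $Z$ is a hyperplane, and Theorem \ref{det} gives the result. \qed

\medskip
We do not know whether the hypothesis of this corollary can be removed. Our proof
depends on Theorem \ref{ES}, and it does not settle the conjectures of [BL] and
[L3] for other quiver varieties or for general symplectic resolutions.

\end{document}
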